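\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bbG}{\mathbb G}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\mix}{\mathsf m}
\newcommand{\cost}{\mathsf c}
\newcommand{\ut}{\underline\tau}
\newcommand{\Sub}{\textbf{(SubCrit)}}
\newcommand{\Sup}{\textbf{(SupCrit)}}
\newcommand{\Cont}{\textbf{(ContCrit)}}
\newcommand{\Disc}{\textbf{(DiscontCrit)}}

\title{The quadrichotomy for the planar random-cluster model\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Duminil-Copin and Tassion proved that, on a biperiodic planar graph with the symmetries of the square, the random-cluster model with $q\ge1$ is subcritical, supercritical, critical discontinuous or critical continuous. We prove such a quadrichotomy on every biperiodic planar graph. The exponential estimates of the first three cases are unchanged. In the last case, the box-crossing property holds at every scale, uniformly in the boundary conditions, after an area-preserving linear map that may depend on the scale. A single rotational symmetry of order at least three makes these maps unnecessary.
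\end{abstract}

\section{Introduction}

\subsection{Framework and motivation}

Let $\bbG$ be a connected plane graph with polygonal edges, invariant under the translations of $\bbZ^2$, with finitely many orbits of edges and with a vertex at $0$. Fix $\bbZ^2$-periodic weights $p_e\in(0,1)$ and $q\ge1$. \emph{No other symmetry is assumed.}

A boundary condition $\xi$ on a finite subgraph $D$ is a partition of its boundary. The random-cluster measure $\phi^\xi_D$ gives to $\omega\in\{0,1\}^{E(D)}$ a probability proportional to
\[
q^{k_\xi(\omega)}\prod_e\Big(\frac{p_e}{1-p_e}\Big)^{\omega_e},
\]
where $k_\xi(\omega)$ counts the clusters after identifying the vertices in each class of $\xi$. We write $0$ and $1$ for free and wired boundary conditions, and $\phi^0,\phi^1$ for the corresponding infinite-volume measures. Open paths are called \emph{black} and dual-open paths \emph{white}.

The quadrichotomy of \cite[Theorem 2]{DT}, which builds on \cite{DST}, is a basic tool for this model. Its proof uses a quarter turn and the reflections in both axes. Without them two things could go wrong. Crossings might be impossible to glue. Also, interfaces might be nearly free in one direction and costly in the others, a behavior that fits none of the four cases. We address both problems.

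\subsection{Renormalization of crossing probabilities}

Set $\Lambda_n=[-n,n]^2$. Let $\mathcal D_n$ (resp.\ $\mathcal D_n^*$) be the event that $\Lambda_n$ contains a black (resp.\ white) path of diameter at least $n$.

\begin{theorem}[Quadrichotomy without symmetry]\label{thm:main}
Exactly one of the following holds, for some $c>0$ and all large $n$.
\begin{description}
\item[(SubCrit)] $\phi^1_{\Lambda_{2n}}[\mathcal D_n]\le e^{-cn}$.
\item[(SupCrit)] $\phi^0_{\Lambda_{2n}}[\mathcal D^*_n]\le e^{-cn}$.
\item[(DiscontCrit)] $\phi^0_{\Lambda_{2n}}[\mathcal D_n]\le e^{-cn}$ and $\phi^1_{\Lambda_{2n}}[\mathcal D^*_n]\le e^{-cn}$.
\item[(ContCrit)] There is $L_n\in\mathrm{SL}_2(\bbR)$ with the following property. Let $\rho\ge1$, let $R$ be a $\rho n\times n$ rectangle of any position and orientation, and let $\overline R$ be its $n$-neighborhood. For each of the two colors and every $\xi$,
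\[
\phi^\xi_{L_n\overline R}\,[\,L_nR\text{ is crossed lengthwise by a path of that color}\,]\ge c^{\rho}.
\]
\end{description}
\end{theorem}

The first three cases imply those of \cite{DT}. The next statement shows that the maps $L_n$ are canonical and that the theorem contains the symmetric one.

\begin{corollary}\label{cor:maps}
Assume \Cont. If $(L_n')$ is another valid sequence, then $L_n^{-1}L_n'$ is bounded. Moreover $L_n^{-1}L_{2n}$ is bounded and $\|L_n\|\le Cn^{1-c}$. If the weighted graph is invariant under a rotation of order at least three, one may take $L_n=\mathrm{Id}$.
\end{corollary}

\subsection{Applications}

\begin{corollary}\label{cor:app}
Under \Cont, $\phi^0=\phi^1$ and $n^{-C}\le\phi^0[0\leftrightarrow\partial\Lambda_n]\le n^{-c}$ for large $n$. Under \Disc, this probability decays exponentially and $\phi^1[0\leftrightarrow\infty]>0$. The same holds for the dual model.

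If $p_e\equiv p$, then \Sub\ holds exactly for $p<p_c$ and \Sup\ exactly for $p>p_c$.
\end{corollary}

At $p_c$, on any biperiodic planar graph, the following are therefore equivalent: absence of an infinite cluster for $\phi^1$, the equality $\phi^0=\phi^1$, failure of exponential decay for $\phi^0$, and \Cont.

\subsection{Earlier work and a remaining question}

The general RSW theorem of K\"ohler-Schindler and Tassion \cite{KT} needs the symmetries of the square. Without symmetry, sharpness and the duality relation for $p_c$ are proved in \cite{DRT}. Critical crossing estimates are known where there is an integrable structure: on isoradial graphs \cite{DLM,HM}, and for $q=2$ through s-embeddings \cite{Che,Mah,CW}. For independent percolation with little symmetry, shapes adapted to the scale appear in \cite{Kes,BR,DTT}.

Several tools below are borrowed. Strip rates, the gluing of arches and the pushing argument of Section~\ref{sec:ren} are adapted from \cite{DT}. Section~\ref{sec:thin} compares an interface with a translate of itself, in the spirit of Aizenman and Higuchi \cite{Aiz,Hig}; see also \cite{GM}. The principle that a curve avoiding its translates is nearly straight is familiar from Aubry--Mather theory. The new steps are Propositions~\ref{prop:comb} and~\ref{prop:thin}, and the renormalization over shapes in Section~\ref{sec:proof}.

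We expect that $L_n=\mathrm{Id}$ is always possible, but we do not prove it. Nor do we decide which critical case occurs for a given $q$.

\paragraph{Organization.} Section~\ref{sec:pre} defines the crossing cost of a parallelogram. We minimize it over parallelograms of given area. A bounded minimum gives \Cont, and we must show that a large minimum keeps growing. Section~\ref{sec:rsw} contains the RSW theory and Section~\ref{sec:ren} the renormalization inequalities. Section~\ref{sec:thin} shows that a cheap interface can be confined to a thin strip. Sections~\ref{sec:proof} and~\ref{sec:cor} prove the theorem and its corollaries.

\section{Preliminaries}\label{sec:pre}

\subsection{Classical properties}

We use the FKG inequality, the spatial Markov property, finite energy and duality \cite{Gri}. We often specify a measure by declaring each edge closed, random or open. The measure is stochastically increasing in this datum and in the boundary conditions; we call this \emph{monotonicity}. An extremal crossing (lowest, leftmost, and so on) is found without examining the edges beyond it. There it induces wired boundary conditions if black and free ones if white. Measures on infinite strips are defined as limits, which by finite energy do not depend on the ends.

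Our setting is stable under duality, so each statement remains true with the colors exchanged.

\subsection{Frames and lattice conventions}

A \emph{frame} is a basis $E$ of $\bbR^2$, and its \emph{area} is $|\det E|$. To work in $E$ is to treat it as an orthonormal basis $(e_1,e_2)$. A distance is \emph{microscopic} if, in the original embedding, it is bounded by a constant depending only on $\bbG$. Fix a large such constant $r$. The \emph{mesh} of $E$ is the diameter, measured in $E$, of the original disc of radius $r$. We only use frames of mesh at most $1/100$.

Sets are identified with the edges whose midpoints they contain. Crossings keep a microscopic margin from the sides that they do not join. All translations are rounded to $\bbZ^2$, and we do not mention this when there is room to spare.

Rounding does matter for paths that must end exactly on a line. Such a line is replaced by a simple path $\Gamma$ of $\bbG$ that follows it with microscopic deviation and microscopic backtracking. Paths ending on $\Gamma$ do not use its edges. We then have the following.
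\begin{itemize}
\item[(EXT)] At the cost of a constant factor in probability, a path lying above $\Gamma$ and ending on it can be prolonged microscopically to a parallel line at microscopic distance below $\Gamma$.
\end{itemize}
Indeed, condition on the edges above $\Gamma$, choose the path, and apply finite energy on and below $\Gamma$.

\subsection{Rates and costs}

A \emph{band} is the region between two parallel lines. Its black \emph{rate} under a strip measure $\mu$ is
\[
\lim_{L\to\infty}-\tfrac1L\log\mu[\text{the band is crossed by a black path over a length }L].
\]
The limit is taken along a fixed ultrafilter of original lengths, and a change of frame only changes the unit of length. By finite energy, rates are unaffected by lattice translations and by boundary conditions at the two ends.

Consider a band of direction $u$ and thickness $h$ with one side through $0$. Let $a_u(h)$ be its black rate when its sides are free, and $b_u(h)$ its white rate when they are wired. Set
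\[
\tau_u=\max(a_u,b_u),\qquad \ut_u=\min(a_u,b_u).
\]
These are non-increasing in $h$. In the original units, finite energy gives $c(h)\le\ut_u(h)\le\tau_u(h)\le C$ for $h\ge r$, uniformly in $u$.

Let $R$ be a parallelogram cut out of a band $S$. Let $\mix(R)$ be the probability of a black crossing of $R$ in the direction of $S$, when $S\setminus R$ is open and the complement of $S$ is closed. Define $\mix^*(R)$ by exchanging the colors, and let
\[
\cost(R)=-\log\min(\mix(R),\mix^*(R)).
\]
Shortening or widening $R$ decreases $\cost(R)$. The \emph{cost} $Q(E)$ of a frame is the larger of the costs of $[-5,5]\times[-\frac12,\frac12]$ and $[-\frac12,\frac12]\times[-5,5]$, both crossed lengthwise. By monotonicity, $\mix$ of the first plus $\mix^*$ of the second is at most $1$. Hence $Q(E)\ge\log2$.

\begin{lemma}\label{lem:mix}
Let $R$ have direction $u$, length $\ell$ and thickness $2h$, both large compared with the mesh.
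\begin{enumerate}
\item[(i)] $\cost(R)\le2\ell\,\tau_u(h)$.
\item[(ii)] Under any boundary conditions, condition on the two outermost lengthwise white crossings of $R$. A black crossing lies between them with probability at most $q\,\mix(R)$. They are joined by a white path with probability at least $(1-\mix(R))/q$.
\end{enumerate}
\end{lemma}

\begin{proof}
A crossing of length $L$ of the band of thickness $h$ passes through $L/(2\ell)-O(1)$ disjoint translates of $R$. Each passage has conditional probability at most $\mix(R)$, and similarly for white. This gives (i). For (ii), the most favorable case for black is that the two ends are wired together. Wiring them separately changes probabilities by a factor at most $q$, and then monotonicity applies.
\end{proof}

\begin{lemma}[Gluing]\label{lem:glue}
There is an absolute constant $C_0$ such that the following holds in every frame $E$. A rectangle of any orientation, width $C_0$ and length $\ell\ge C_0$ has a lengthwise crossing of a prescribed color with probability at least $e^{-C_0\ell Q(E)}$, under any boundary conditions on its $C_0$-neighborhood. Moreover $\tau_u(C_0)\le C_0Q(E)$ for all $u$.
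\end{lemma}

\begin{proof}
Use the measure defining $\mix(R)$ for $R=[-5,5]\times[-\frac12,\frac12]$. The part of $R$ over $[-2,2]$ has a black crossing with probability at least $e^{-Q(E)}$. Given the edges there, the squares over $[-4,-3]$ and $[3,4]$ have vertical white crossings with probability at least $e^{-2Q(E)}$. Conditioning on the outermost ones shows that the black crossing has $\phi^0_R$-probability at least $e^{-3Q(E)}$. The same holds vertically and for white. Now use FKG for a chain of such crossings along the axis of the given rectangle or band.
\end{proof}

A \emph{window} of size $s$ is a rotated and translated copy of $[-s,s]\times[0,s]$. Its bottom side is the \emph{base}, and the other three sides form the \emph{rim}. Let $J$ be an interval of the base. An \emph{arm} from $J$ is a path in the window from $J$ to the rim. An \emph{arch} over $J$ is a path in the window joining the two components of the base minus $J$. If there is no arch of one color over $J$, there is an arm of the other color from $J$.

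\begin{lemma}[Chains of arches]\label{lem:chain}
Let $|J|$ be large compared with the mesh. Place translates of a window, at spacing about $|J|/2$, with their bases at microscopic distance from a segment of length $\ell\ge|J|$. Suppose that each has a black arch over its copy of $J$ with probability at least $\pi$. Then, with probability at least $(c\pi)^{C\ell/|J|}$, a black path runs the length of the segment within microscopic distance of the windows.
\end{lemma}

\begin{proof}
Prolong the arches to a common base line by (EXT), and use FKG. The intervals spanned by the arches cover the segment. In a minimal subcover, consecutive intervals interlace, so their arches meet.
\end{proof}

\subsection{Criteria for decay}

\begin{lemma}\label{lem:decay}
Fix $K\ge2$.
\begin{enumerate}
\item[(i)] In the original units, the $\phi^0_{\Lambda_{Kn}}$-probability of a black path of diameter at least $n$ is at most $C(Kn)^4\exp(-cn\inf_ua_u(CKn))$.
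\item[(ii)] For large $n$, $\phi^0[0\leftrightarrow\partial\Lambda_n]\le\sum_{N\ge n}\phi^0_{\Lambda_{2N}}[\mathcal D_N]$.
\item[(iii)] There is $\eta(K)>0$ such that \Sub\ holds as soon as $\phi^1_{\Lambda_{K}}[\Lambda_1\leftrightarrow\partial\Lambda_2]<\eta(K)$ in some frame.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take a union bound over two vertices $x,y$ of the path at distance at least $n$. By finite energy we may assume $y-x\in\bbZ^2$. The translates of $\{x\leftrightarrow y\}$ by multiples of $y-x$ yield a crossing of a band of thickness $CKn$, and FKG applies.

(ii) In a large free box, the cluster of $0$ has radius in $[N,N+1)$ for some $N\ge n$. Revealing the clusters that leave $\Lambda_{N+1}$ induces free boundary conditions on the rest.

(iii) This is the usual coarse graining \cite[Section 4]{DT}. A path of diameter $n$ in the frame determines one of $C^n$ coarse paths. Along it there are $n/(CK^2)$ crossed annuli with disjoint $K$-boxes, and each is crossed with conditional probability at most $\eta(K)$.
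\end{proof}

\subsection{Sequences of frames}

In Sections~\ref{sec:rsw}--\ref{sec:thin} we assume that \emph{neither \Sub\ nor \Sup\ holds}. We work in a sequence of frames with mesh tending to $0$, and we are given numbers $Q=Q_k\to\infty$. The index $k$ is omitted, and \emph{fixed} means independent of $k$.

Limits in $k$, including the symbols $O$ and $o$, are taken along a non-principal ultrafilter. An event is \emph{likely} if its probability tends to $1$, \emph{unlikely} if it tends to $0$, and \emph{possible} if the limit is positive. A statement valid for every fixed value of a parameter remains valid when the parameter tends to $0$ or $\infty$ slowly enough.

\begin{lemma}[Choice of a scale]\label{lem:scale}
Let $\varepsilon\to0$. Let $X(I)$ be uniformly bounded random variables, increasing in the interval $I\subset[-1,1]$. There are $x\in[-\frac12,\frac12]$ and $w\to0$ with $w/\varepsilon\to\infty$ such that $X(x+wI)-X(x+wI')\to0$ in $L^1$ for all fixed non-degenerate intervals $I,I'$. One choice works for finitely many such families.
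\end{lemma}

\begin{proof}
Let $f(j)$ be the average of $\mathbb EX(I)$ over the dyadic intervals of length $2^{-j}$ in $[-\frac12,\frac12]$, summed over the families. It is bounded and non-increasing. For fixed $n$, the pigeonhole principle gives $j$ with $2^{-j-2n}\ge\varepsilon$ and $f(j)-f(j+2n)\to0$. So for some dyadic $I$ of length $2^{-j}$, the sum of $\mathbb E[X(I)-X(I')]$ over its $4^n$ dyadic subintervals $I'$ tends to $0$. Let $x$ be the center of $I$, set $w=2^{-j-n}$, and let $n\to\infty$ slowly.
\end{proof}

\section{Russo--Seymour--Welsh theory}\label{sec:rsw}

Let $J_1<\dots<J_N$ be disjoint intervals in the central hundredth of the base of a window. The \emph{comb} event asks for an arm from each $J_i$, black for even $i$ and white for odd $i$. We say that \emph{there are combs of size $s$} if, for every fixed $N$, this event is possible for some choice of a window of size $s$, of the intervals, and of a measure in which all edges within distance $s$ of the window are random.

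We show that combs produce a direction of negligible rate, and that in their absence the usual RSW estimates hold.

\subsection{Combs are straight}

\begin{proposition}\label{prop:comb}
There is an absolute constant $C_1$ with the following property. Suppose that $\tau_u(s/C_1)=O(Q)$ for all $u$, and that $\tau_u(C_1s)\ge cQ$ for three directions at mutual angles $\pi/3$. If there are combs of size $s$, then some fixed direction $u$ satisfies $\tau_u(\delta)=o(Q)$ for every fixed $\delta>0$.
\end{proposition}

The white arms delimit many corridors. Imposing free boundary conditions on all of them at once costs $O(Q)$, so most are cheap to cross. A cheap corridor that bends would cross its own translates and create cheap arches. The lower bound on the rates forbids this.

\begin{proof}
Two of the three directions have a large rate for the same color, say black. Make them the axes, by a change of coordinates of bounded distortion. With $t=s/20$, we may assume that the $J_i$ lie in $\Lambda_t$ and the rim lies outside $\Lambda_{6t}$. Fix $\varepsilon>0$. We will choose $\theta$ small and then $N$ large. Constants $C$ do not depend on $\varepsilon,\theta,N$.

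\medskip\noindent\emph{Step 1: corridors.}
For $i$ divisible by $4$, let $K_i$ be the region between the leftmost white arm from $J_{i-1}$ and the rightmost white arm from $J_{i+1}$. On the comb event, these corridors are disjoint and each is crossed by a black arm. Let $\mu_K$ be the measure on a corridor $K$ with free sides and both ends wired together.

The corridor $K_i$ is found without looking inside it. So the probability that the comb occurs while $\mu_{K_i}[\text{black crossing}]<\eta$ is at most $\eta$. For $\eta=\eta(N)>0$ small, it is therefore possible that the comb occurs with
\[
\mu_{K_i}[\text{black crossing}]\ge\eta\quad\text{for all }i.
\]
Fix such a configuration $\omega$. From now on the corridors are deterministic.

\medskip\noindent\emph{Step 2: most corridors are cheap.}
The left side of each corridor crosses, in the short direction, one of the four rotations of $R=[-5t,5t]\times[2t,5t]$. We may assume that at least $N/20$ of these sides contain vertical crossings of $R$. Choose one crossing in each, and order them from left to right as $\gamma_1,\gamma_2,\dots$ Let $\sigma_j$ be the first crossing of $S=\bbR\times[3t,4t]$ contained in $\gamma_j$. The $\sigma_j$ are in the same order. Let $A_j$ be the event that $S$ has a black crossing lying between $\gamma_j$ and $\gamma_{j+1}$, and also between $\sigma_j$ and $\sigma_{j+1}$.

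If every corridor has a black crossing, then every $A_j$ occurs. Indeed, one of these crossings separates $\gamma_j$ from $\gamma_{j+1}$ in the window. It also separates them in $R$, because $R$ can meet the base on only one side of the $J_i$. So $R$ has a vertical black crossing between them, and this crossing separates $\sigma_j$ from $\sigma_{j+1}$.

Now sample the corridors independently with laws $\mu_{K_i}$ and close all other edges. All the $A_j$ occur with probability at least $\eta^N$. Given the edges in $S$, Lemmas~\ref{lem:mix}(i) and~\ref{lem:glue} provide horizontal white crossings of $R$ above and below $S$ with probability at least $e^{-CQ}$. Given the outermost ones, the cells between the $\gamma_j$ are independent with free boundary conditions. Therefore
\[
\prod_j\phi^0_R[A_j]\ge\eta^Ne^{-CQ}.
\]
Call an increasing event \emph{cheap} if its $\phi^0_R$-probability is at least $e^{-\theta Q}$. All but $C/\theta$ of the $A_j$ are cheap. All but $C/\varepsilon$ of the gaps between the starting points of the $\sigma_j$ are at most $\varepsilon$. For $N$ large we can thus relabel so that $A_0,\dots,A_3$ are cheap and $\sigma_0,\dots,\sigma_4$ start in an interval of length $4\varepsilon$.

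\medskip\noindent\emph{Step 3: straightness.}
For $\theta$ small, the following holds.
\begin{itemize}
\item[$(*)$] Two translates of cheap events cannot force, after microscopic additions, a black arch of size $Ct$ over a given horizontal interval of length $\varepsilon$.
\end{itemize}
Otherwise FKG, (EXT) and Lemma~\ref{lem:chain} would give $a_{e_1}(Ct)\le C(\theta Q+1)/\varepsilon$, against the assumption.

Let $z\in\sigma_i$ and $z'\in\sigma_{i'}$, with $i,i'\in\{1,2,3\}$, have heights differing microscopically. We claim that their abscissas differ by less than $10\varepsilon$. Suppose that $z$ is at least $10\varepsilon$ to the right of $z'$, and let $v$ be a lattice vector microscopically close to $z-z'$. The event $A_i$ gives a crossing $\pi$ with $z$ on its left. The translate of $A_{i'-1}$ by $v$ gives a crossing $\pi'$ with $z'+v$ on its right. The starting interval of $\pi'$ is at least $5\varepsilon$ to the right of that of $\pi$. Prolong both paths by (EXT) to crossings of a common band, and open all edges at microscopic distance from $z$. If $\pi$ and $\pi'$ are disjoint, then $\pi$ is to the left of $\pi'$, so both meet the segment $[z,z'+v]$. In either case they are connected, which contradicts $(*)$.

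Let $g(y)$ be the abscissa of a point of $\sigma_1$ at height $y$. By the claim, the paths $\sigma_1,\sigma_2,\sigma_3$ and the region between them stay within horizontal distance $10\varepsilon$ of the graph of $g$. Hence $A_1$ gives a cheap crossing of any band $\bbR\times[y,y+h]\subset S$, with endpoints within $10\varepsilon$ of $g(y)$ and $g(y+h)$.

Suppose that the increments $g(y+h)-g(y)$ for two values of $y$ differ by more than $100\varepsilon$. Translate the crossing with the smaller increment into the band of the other, so that its starting interval is centered $50\varepsilon$ further right. It then ends further left. After prolongation the two crossings intersect, again contradicting $(*)$. Therefore
\[
|g(y+h)-2g(y)+g(y-h)|\le100\varepsilon .
\]
On $[3.1t,3.9t]$, subtract from $g$ the affine function with the same end values, and let $M$ be the supremum norm of the difference. Taking $y+h$ or $y-h$ to be an endpoint gives $2M\le M+100\varepsilon$. So $g$ is within $100\varepsilon$ of an affine function.

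\medskip\noindent\emph{Step 4: conclusion.}
Since $\omega\in A_1\cap A_2$, it contains five lengthwise crossings, of alternating colors, of a rectangle of length $t/2$ and width $C\varepsilon$. The rectangle can be taken from a fixed finite family, so this event is possible for one fixed rectangle. Let $u$ be a limit point of the directions of these rectangles as $\varepsilon\to0$. By Lemma~\ref{lem:mix}(ii), applied to both colors, rectangles of direction $u$, length $t/4$ and any fixed width $\varepsilon$ have cost $O(1)$.

By Lemma~\ref{lem:mix}(i) in the direction $u^\perp$, the frame $(\frac t{50}u,\varepsilon u^\perp)$ has cost at most $O(1)+C\varepsilon Q$. Lemma~\ref{lem:glue} gives $\tau_u(C_0\varepsilon)\le O(1)+C\varepsilon Q$. Let $\varepsilon\to0$.
\end{proof}

\subsection{Crossings with favorable boundary conditions}

Fix a direction and draw it horizontally. Let $\kappa(\delta,H)$ be the larger of two rates of the band $\bbR\times[0,\delta]$ in the strip $\bbR\times[-H,H]$: the black rate with wired sides, and the white rate with free sides.

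Next consider the strip $\bbR\times[0,3\delta]$ with one side wired and the other free. Take the smaller of the black and white rates of its middle third. Let $\beta(\delta)$ be the maximum of this quantity over the two choices of the wired side.

\begin{lemma}\label{lem:rsw}
Suppose that there are no combs of size $s$, and that $\tau_u(s)=O(Q)$ for all $u$. Then, in any sequence of directions, $\beta(\delta)=O(1)$ and $\kappa(\delta,H)=o(Q)$ for $10s\le\delta\le11s$ and every fixed $H\ge11s$.
\end{lemma}

\begin{proof}
Place a window of size $s$ in the middle of the strip defining $\beta$. If arches of both colors were unlikely over all fixed intervals, all arms would be likely and there would be combs. So some arch is possible. Translate it along the strip by lattice vectors whose vertical components are microscopic and have the sign favoring its color. By monotonicity its probability does not decrease. Lemma~\ref{lem:chain} gives $\beta=O(1)$.

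Call a direction \emph{good} if, for every fixed $K$, a black arch of size $s$ over some fixed interval in that direction is possible under $\phi^1_{\Lambda_K}$. We claim that every direction is good.

Suppose that the horizontal one is not. Then white arms from all fixed intervals are likely under some $\phi^1_{\Lambda_K}$. Assume that, in every fixed wired box, it is possible for $\Lambda_{100s}$ to contain a black path of vertical extent $3s$. By a union bound, it is then possible for a black path to start from a given short interval of a given horizontal line and to rise by $2s$ while staying above the line. By translation and (EXT), black arms from all fixed intervals of our window are possible under $\phi^1_{\Lambda_K}$. FKG now produces combs, a contradiction.

So black paths of vertical extent $3s$ in $\Lambda_{100s}$ are unlikely in some wired box. By Lemma~\ref{lem:chain}, the vertical direction is not good either. The same argument then excludes paths of horizontal extent $3s$, and Lemma~\ref{lem:decay}(iii) gives \Sub. This proves the claim.

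Fix a large $\ell$. By the claim and Lemma~\ref{lem:chain}, a black crossing of $[0,\ell]\times[0,\delta]$ is possible in every fixed wired box. In the wired strip $\bbR\times[-H,H]$, a vertical black crossing within a column of width $2s$ has probability at least $e^{-CHQ}$, by Lemma~\ref{lem:mix}(i). Condition on the outermost such crossings in two columns on either side of $[0,\ell]$. This shows that the horizontal crossing has probability at least $c(\ell)e^{-CHQ}$ in the strip. Gluing translates with further vertical crossings bounds the black rate by $CHQ/\ell+O(1)$. Since $\ell$ is arbitrary and the same holds for white, $\kappa=o(Q)$.
\end{proof}

\section{The renormalization inequalities}\label{sec:ren}

The next lemma holds in any single frame. It follows \cite[Section 5]{DT}, with one more case, because without reflections the two orientations of an interface may behave differently. We omit the direction, and denote horizontal bands by their ranges of heights.

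\begin{lemma}\label{lem:ren}
Let $\delta$ be the height of a lattice vector, large compared with the mesh. Let $K\ge10$ and $\lambda\ge1$ be integers, $H=K\delta$ and $\kappa=\kappa(\delta,4\lambda H)$. Then
\begin{align}
\tau(3H)&\le(1+1/\lambda)\,\big(\ut(H)+\kappa\big),\label{eq:R1}\\
\ut(10\delta)&\le(1+1/\lambda)\,\big(\tau(H)+\kappa+2K\beta(\delta)\big).\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
For $0\le i\le\lambda$ set $t_i=H+i(H+5\delta)$. In the wired strip $[0,t_\lambda+5\delta]$, ask for black crossings of the thin bands $[t_i+2\delta,t_i+3\delta]$. Then ask for white crossings of the thick bands $[t_i-H,t_i]$. By FKG and monotonicity, this event has rate at most $(\lambda+1)(\kappa+b(H))$.

On this event, $\lambda$ of the black crossings are each enclosed between two white ones in a band of thickness $3H$. Condition on the two outermost enclosing crossings and on all edges not between them. The other requirements are then determined, and the black crossing has rate at least $a(3H)$. Removing the black crossings one at a time gives $\lambda a(3H)\le(\lambda+1)(\kappa+b(H))$. Together with the dual inequality, this proves \eqref{eq:R1}.

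For \eqref{eq:R2}, consider first the strip defining $\beta$ with free bottom. Exchanging the colors and turning the picture upside down if needed, we may assume that its white rate is at most $\beta$. White crossings can then be \emph{pushed up}, in the following sense. Condition on the lowest white crossing of a band $[s,t]$ and on the edges outside $[s,\max(t,s+3\delta)]$. Above the crossing, the measure in $[s,s+3\delta]$ is dominated by the one with free bottom and wired top. Taking the upper envelope of two crossings, we obtain a white crossing of $[s+\delta,\max(t,s+2\delta)]$ at an additional rate $\beta$.

After at most $K$ pushes in each thick band, we have white crossings of the bands $[t_i-\delta,t_i]$, and the black crossings are still present. Now use the strip with wired bottom.
\begin{itemize}
\item If its white rate is at most $\beta$, white crossings can be pushed down. From each thin white band, create further white crossings one step at a time, down to $[t_i+4\delta,t_i+5\delta]$. This encloses $\lambda$ black crossings between white ones in bands of thickness $6\delta$.
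\item Otherwise black crossings can be pushed up. From each black band, create further black crossings up to $[t_{i+1}-3\delta,t_{i+1}-2\delta]$. This encloses $\lambda$ white crossings between black ones in bands of thickness $6\delta$.
\end{itemize}
Either way we use at most $K$ more pushes for each $i$. The resulting event has rate at most $(\lambda+1)(\kappa+\tau(H)+2K\beta)$ and, as above, at least $\lambda\,\ut(10\delta)$.
\end{proof}

Apply \eqref{eq:R1}, \eqref{eq:R2} and again \eqref{eq:R1}, with $\lambda=1$. Under the assumptions of Lemma~\ref{lem:rsw}, we get in any sequence of directions
\begin{equation}\label{eq:stable}
\tau_u(400s)\le8\,\ut_u(H)+o(Q)\qquad\text{for every fixed }H.
\end{equation}

\section{Thinning of interfaces}\label{sec:thin}

Proposition~\ref{prop:comb} needs upper bounds on rates at a smaller scale. These would fail if interfaces oscillated quickly with a rigid amplitude, being cheap in a thick band and very costly in a thinner one. We now exclude this.

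\begin{proposition}\label{prop:thin}
Suppose that, for some constants $c,C>0$,
\begin{equation}\label{eq:hyp}
cQ\le\tau_{e_2}(w)\le CQ\ \text{ for every fixed }w>0,\qquad\tau_{e_1}(1)=o(Q).
\end{equation}
Then the horizontal rectangle $[0,10]\times[0,\delta]$ has cost $O(Q)$ for every fixed $\delta>0$.
\end{proposition}

We first build a measure with one horizontal interface, far from the boundary. We then compare it with the interface joining the tips of two slits. Placing the tips at record points of the first interface shows that the second one cannot rise. By symmetry it cannot descend either, so it is flat.

\subsection{Preparation}

To \emph{stretch by $w$} is to replace the frame $(e_1,e_2)$ by $(we_1,e_2)$. If $\Theta\to\infty$ slowly, then \eqref{eq:hyp} survives every stretch by $w=w_k\in[1,\Theta]$. It suffices to prove the proposition after any one of these stretches. By Lemma~\ref{lem:mix}(i), for every fixed $w$,
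\begin{equation}\label{eq:frames}
\text{the frame $(we_1,2e_2)$ has cost at most $CQ$, with $C$ independent of $w$.}
\end{equation}

\noindent\emph{Step 1: removing combs.}
By \eqref{eq:frames} and Lemma~\ref{lem:glue}, $\tau_u(2C_0)=O(Q)$ for all $u$. A fixed non-horizontal direction cannot have rate $o(Q)$ at a fixed thickness. Otherwise it would span with $e_1$ a frame of cost $o(Q)$, and Lemma~\ref{lem:glue} would contradict \eqref{eq:hyp}.

Thus Proposition~\ref{prop:comb} applies with $s=2C_0C_1$, and the direction it provides must be horizontal. So if there are combs of size $s$ after some stretch, we are done by Lemma~\ref{lem:mix}(i). Assume from now on that there are none. Then \eqref{eq:stable} gives
\begin{equation}\label{eq:both}
\ut_{e_2}(w)\ge cQ\quad\text{for every fixed $w$, with $c$ independent of $w$.}
\end{equation}

\noindent\emph{Step 2: confinement.}
We claim that for a large enough fixed $h\ge s$, and every fixed $\ell$,
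\begin{equation}\label{eq:conf}
\mix([0,\ell]\times[0,h])\to1,\qquad\mix^*([0,\ell]\times[0,h])\to1.
\end{equation}
Suppose that the first limit fails. Work in a wired vertical strip of width $C\ell$. By \eqref{eq:frames} and Lemma~\ref{lem:glue}, the rectangle has horizontal white crossings within distance $2C_0$ of its top and bottom with probability at least $e^{-CQ}$. By Lemma~\ref{lem:mix}(ii), the outermost ones are then joined with conditional probability bounded below. Gluing translates of this vertical white path by horizontal ones gives $b_{e_2}(C\ell)\le CQ/h$, with $C$ independent of $\ell$ and $h$. For large $h$ this contradicts \eqref{eq:both}. The second limit is dual.

Decrease $\Theta$ so that \eqref{eq:both} and \eqref{eq:conf} survive all our stretches.

\medskip\noindent\emph{Step 3: vertical crossings.}
We find a stretch by some $w\to\infty$ after which, for every fixed $K$ and every fixed interval $I\subset[-K,K]$,
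\begin{equation}\label{eq:col}
\phi^0_{[-K,K]\times[-100h,100h]}[\text{the column over $I$ has a vertical white crossing}]\to1,
\end{equation}
together with the dual statement.

Let $B=[-\Theta,\Theta]\times[-100h,100h]$. Let $X(I)$ be the indicator, under $\phi^0_B$, of a vertical white crossing of the column over $I$. Apply Lemma~\ref{lem:scale} to this family and its dual, in horizontal units of $\Theta$ and with $\varepsilon=1/\Theta$. Stretch and recenter accordingly.

Under $\phi^0_{3B}$, consider a window of size $s$ at the new origin with vertical base. Black arches over fixed intervals are unlikely, since otherwise Lemma~\ref{lem:chain} would contradict \eqref{eq:both}. As there are no combs, a white arch is possible. By Lemma~\ref{lem:chain}, the event $X([-2s,2s])=1$ is possible.

By the choice of scale, it is then possible that the columns over $[-K-1,-K]$ and $[K,K+1]$ are both crossed. Given that, a crossing over $I$ is likely. Conditioning on the outermost crossings of these two columns gives a free domain containing the box in \eqref{eq:col}. Monotonicity proves \eqref{eq:col}.

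\medskip\noindent\emph{Step 4: the reference measure.}
Let $\mu$ be the measure in which the edges of the rhombus $|x|+|y|/(100h)\le1$ are random. The other edges are open above the horizontal axis and closed below it. By \eqref{eq:conf}, a horizontal black crossing of the rhombus at heights $[h,2h]$ is likely. So are white crossings at heights $[-2h,-h]$ and $[-5h,-4h]$.

Let $Y(I)$ be the largest height reached by a white path that starts at height $-20h$ and stays in $I\times[-20h,\infty)$. Let $\varepsilon\to0$ slowly, with $\varepsilon\ge1/w$. Condition on the highest white crossing at heights $[-2h,-h]$ and use \eqref{eq:col} below it. It is then likely that $-2h\le Y(I)\le2h$ for all $I\subset[-\frac23,\frac23]$ of length at least $\varepsilon$.

Apply Lemma~\ref{lem:scale} to $Y$ and to its analogue for black paths descending from height $20h$. Rescale horizontally and recenter once more. The total stretch is still in $[1,\Theta]$, and we now have:
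\begin{itemize}
\item[(a)] $Y(I)-Y(I')\to0$ in probability for all fixed intervals $I,I'$. Their common limit law is supported in $[-2h,2h]$. Let $T$ be the minimum of its support.
\item[(b)] Translating a decreasing event downwards by a fixed positive amount, and horizontally by a bounded amount, does not decrease its $\mu$-probability.
\end{itemize}
Property (b) follows from monotonicity, since the slopes of the rhombus now tend to $0$.

\subsection{The interface between two slits}

Let $z,z'\in\bbZ^2$ have heights differing microscopically, with $z$ to the left of $z'$. The \emph{slit box} is $[z_1-1,z_1'+1]\times[z_2-10h,z_2+10h]$, with one horizontal slit from its left side to $z$ and another from $z'$ to its right side. The edges of the slits are open, and the edges touching them from below are closed. The boundary is wired above the slits and free below them. Up to translation, this measure depends only on $g=z'-z$, and we call it $\nu_g$.

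The \emph{upper left arc} consists of the upper side of the left slit and the part of the left side above it. The upper right, lower left and lower right arcs are defined similarly. Let $U_\delta$ be the event that a white path joins the free boundary to height $z_2+\delta$. Let $\mathcal G$ be the set of lattice vectors within original distance $r$ of the segment $[20,30]\times\{0\}$.

\begin{lemma}\label{lem:slit}
For every fixed $\delta>0$, the average of $\nu_g[U_\delta]$ over $g\in\mathcal G$ tends to $0$.
\end{lemma}

\begin{proof}
We use two comparisons between $\mu$ and $\nu_g$. Both follow from the Markov property and monotonicity.
\begin{itemize}
\item[(C1)] Suppose that an exploration of $\mu$ finds a white path in the slit box from $z$ to either $z'$ or the upper right arc, without examining the region above it. In that region the conditional law is dominated by $\nu_g$. So the conditional probability that the white cluster of the path, within the box, reaches height $z_2+\delta$ is at least $c\,\nu_g[U_\delta]$. The constant $c$ accounts for the boundedly many edges at the tips.
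\item[(C2)] Let $\mathcal B$ be the event that a black path avoiding the slits joins the two lower arcs in the box. Below the highest such path, $\mu$ dominates $\nu_g$. A white path that starts at the bottom and stays in a column between the slits lies below this path. So the $\mu$-probability that $\mathcal B$ occurs and such a white path reaches height $z_2+\delta$ is at most $\nu_g[U_\delta]$.
\end{itemize}
Let $\delta<h/10$ and $F=\{Y([-3,-2])<T+\delta\}$. By (a), $F$ is possible and
\begin{equation}\label{eq:F}
F\cap\{Y([-3,32])\ge T+2\delta\}\quad\text{is unlikely.}
\end{equation}
Also, $Y(I)>T-\delta$ is likely for every fixed $I$.

\medskip\noindent\emph{One value of $g$.}
Reveal $F$. Then reveal the leftmost white path from height $-20h$ to height $T-\delta$ in the column over $[0,\frac12]$, and the rightmost one in the column over $[4,\frac92]$. By finite energy, prolong them to lattice points $z,z'$ whose slits lie microscopically above the explored region. Finally reveal the lowest white crossing joining the two paths at heights $[-5h,-4h]$. It is possible that $F$ holds and all of this succeeds. By (C1) and \eqref{eq:F}, there is a deterministic $g_0$, of length between $3$ and $5$, such that
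\begin{equation}\label{eq:g0}
\nu_{g_0}[U_{3\delta}]\to0 .
\end{equation}
We have no control over the value of $g_0$. The rest of the proof transfers \eqref{eq:g0} to most $g\in\mathcal G$.

\medskip\noindent\emph{A likely connection.}
Let $\mathcal L(z)$ be the event that, in $z+[-1,10]\times[-9h,11h]$, a white path joins the bottom to the upper left arc of the slit ending at $z$, without crossing this slit. Let $\mathcal R(z')$ be the mirror event for a right slit.

Place the slit box for $g_0$ with $z$ near $(0,T-5\delta)$. It is likely that $Y([1,2])>T-\delta$. By (C2) and \eqref{eq:g0}, $\mathcal B$ is unlikely. When $\mathcal B$ fails, a white path in the slit box joins the bottom to the top or to one of the upper arcs. Reaching the top is unlikely, because of the black crossing at heights $[h,2h]$. So $\mathcal L(z)\cup\mathcal R(z')$ is likely.

Both events are decreasing, so by FKG one of them is likely. Say it is $\mathcal R(z')$; the other case is the mirror image. By (b), $\mathcal R(\cdot)$ is likely uniformly over the lattice points with abscissa in $[0,32]$ and height microscopically close to $T-6\delta$.

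\medskip\noindent\emph{Most values of $g$.}
Start afresh. Reveal $F$ and the leftmost white path $\gamma$ from height $-20h$ to height $T-6\delta$ in the column over $[0,\frac12]$. Prolong $\gamma$ to a lattice point $z$ as before. Let $F'$ be the possible event that $F$ holds and this succeeds.

The point $z$ is random, but $z+\mathcal G$ lies in a deterministic set of at most $C|\mathcal G|$ lattice points at which $\mathcal R$ is uniformly likely. Hence the average over $g\in\mathcal G$ of $\mu[F'\setminus\mathcal R(z+g)]$ tends to $0$.

Suppose that $F'\cap\mathcal R(z+g)$ occurs, together with the likely white crossing at heights $[-5h,-4h]$. This crossing links $\gamma$ to the path given by $\mathcal R(z+g)$. So a white path in the slit box, weakly to the right of $\gamma$, joins $z$ to the upper right arc. Reveal the lowest one. By (C1),
\[
\big(\mu[F'\cap\mathcal R(z+g)]-o(1)\big)\,\nu_g[U_{8\delta}]\le C\mu\big[F,\ Y([-3,32])\ge T+2\delta\big].
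\]
The right-hand side tends to $0$ by \eqref{eq:F}. Average over $g$, and recall that $\delta$ is arbitrary.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:thin}}

Lemma~\ref{lem:slit} also holds for black paths descending from the wired boundary, with the same proof. So for some $g\in\mathcal G$, the interface of $\nu_g$ likely stays within vertical distance $\delta/2$ of the tips.

Center the picture between the tips. Let $B=[-9,9]\times[-9h,9h]$ and $R=[-6,6]\times[-\delta,\delta]$. By monotonicity,
\begin{equation}\label{eq:A}
\phi^1_B[R\text{ has a horizontal black crossing}]\to1 .
\end{equation}
Given a flat interface, the region above it is wired. So flatness does not decrease the probability that $R+(0,3\delta)$ is entirely open. Conditioning on the latter event therefore keeps flatness likely. By monotonicity,
\begin{equation}\label{eq:B}
\phi^0_B[R\text{ has a horizontal white crossing}\mid R+(0,3\delta)\text{ is open}]\to1 .
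\end{equation}
Undoing the stretch shortens $B$ and $R$, which only improves \eqref{eq:A} and \eqref{eq:B}. So both hold in the initial frame. The assumptions \eqref{eq:hyp} are invariant under $e_2\mapsto-e_2$, so \eqref{eq:B} also holds with $R-(0,3\delta)$.

Now work under $\phi^0_{B'}$, where $B'=[-8,8]\times[-8h,8h]$. By \eqref{eq:frames} with $w$ small and Lemma~\ref{lem:glue}, a black circuit surrounds $R$ with probability at least $e^{-CQ}$. By \eqref{eq:A}, $R$ therefore has a black crossing with probability at least $\frac12e^{-CQ}$. Given any configuration in $R$, white crossings of both $R\pm(0,3\delta)$ are likely by \eqref{eq:B}. Lemma~\ref{lem:mix}(ii) yields $\mix([-5,5]\times[-5\delta,5\delta])\ge e^{-CQ}$. The same holds for $\mix^*$, and $\delta$ is arbitrary.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

For $A$ larger than a constant $A_0$, let $Q_*(A)$ be the infimum of $Q(E)$ over the frames of area $A$. Finite energy in square frames gives $Q_*(A)\le C\sqrt A$.

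Suppose first that $Q_*$ is bounded. Choose a frame of area $(n/C_0)^2$ with bounded cost, and write it as $(n/C_0)L_n$. Lemma~\ref{lem:glue} gives \Cont.

From now on we assume that $Q_*$ is unbounded and that \Sub\ and \Sup\ fail. We prove \Disc.

\subsection{Growth of the cost}

Call $A$ a \emph{record} if $Q_*(A')\le2Q_*(A)$ for all $A'\in[A_0,A]$.

\begin{proposition}\label{prop:grow}
There is $c_1>0$ such that, for every $H$, the following holds for every record $A$ with $Q_*(A)$ large enough. In any frame $E$ of area $A$ with $Q(E)\le2Q_*(A)$, we have $\ut_u(H)\ge c_1Q_*(A)$ for all $u$.
\end{proposition}

\begin{proof}
It suffices to prove the bound along an arbitrary sequence of such frames with $Q=Q_*(A)\to\infty$, and an arbitrary sequence of directions. The \emph{axes} of a frame are the semi-axes of its unit disc.

\medskip\noindent\emph{The mesh tends to zero.}
Otherwise, in the original units, $E$ has a bounded short axis and a long axis of order $A$. Finite energy and Lemma~\ref{lem:glue} along the long axis give $cA\le CQ\le C\sqrt A$. This is absurd, since $A\to\infty$.

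\medskip\noindent\emph{Lower bound.}
For any $u$, the frame $(u/(2\delta),2\delta u^\perp)$ has the same area as $E$, so its cost is at least $Q$. By Lemmas~\ref{lem:mix}(i) and~\ref{lem:glue}, for small $\delta$ this cost is at most $C\tau_u(\delta)/\delta+C\delta Q$. Hence there are absolute constants $\delta_0,c_0>0$ with
\begin{equation}\label{eq:low}
\tau_u(\delta_0)\ge c_0Q\quad\text{for all }u .
\end{equation}

\noindent\emph{Upper bound.}
We claim that $\tau_u(\delta)=O(Q)$ for every fixed $\delta$ and every sequence $u$. Suppose not. Let $\varepsilon\to0$ so slowly that $\varepsilon\tau_u(\delta)/Q\to\infty$ and the mesh is $o(\varepsilon)$. Since $A$ is a record, some frame of area $\varepsilon A$ has cost at most $4Q$. Let $\ell\ge w$ be its axes measured in $E$, so that $\ell w=\varepsilon$, and let $v$ be its long direction. Lemma~\ref{lem:glue} gives
\[
w\,\tau_u(C_0\ell)\le CQ,\qquad\ell\,\tau_v(C_0w)\le CQ .
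\]
By the choice of $\varepsilon$, the first bound forces $C_0\ell>\delta$. The second then gives $\tau_v(C\varepsilon)\le CQ$, with constants depending on $\delta$.

Together with \eqref{eq:low} and $\tau_{v^\perp}(C_0)\le2C_0Q$, this shows that the frame $(\sqrt\varepsilon\,v^\perp,C_0v)$ satisfies \eqref{eq:hyp}. By Proposition~\ref{prop:thin} and Lemma~\ref{lem:mix}(i), the frame $(\sqrt\varepsilon\,v^\perp,\delta v/C_0)$ has cost $O(Q)$. Lemma~\ref{lem:glue} gives $\sqrt\varepsilon\,\tau_u(\delta)=O(Q)$, a contradiction.

\medskip\noindent\emph{Conclusion.}
Let $s=\delta_0/\max(C_1,400)$. By the two bounds, Proposition~\ref{prop:comb} applies, and its conclusion would contradict \eqref{eq:low}. So there are no combs of size $s$. Now \eqref{eq:stable} and \eqref{eq:low} give the result with $c_1=c_0/10$.
\end{proof}

Fix $K$ and let $A,E$ be as in the proposition. Measured in $E$, any frame $E'$ of area $KA$ has axes $\ell\ge\sqrt K\ge w$. Lemma~\ref{lem:glue} along its long direction $v$ gives
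\[
Q(E')\ge c\,\ell\,\tau_v(C_0\sqrt K)\ge c\sqrt K\,Q_*(A),
\]
with $c$ independent of $K$.

Set $\overline Q(A)=\sup_{A'\le A}Q_*(A')$. Any $A'\le A$ with $Q_*(A')\ge\overline Q(A)/2$ is a record. Therefore $\overline Q(KA)\ge c\sqrt K\,\overline Q(A)$ for all large $A$. Taking $K$ large, we get $\overline Q(A)\ge A^{0.49}$ for all large $A$.

Choose a record $A'\le A$ with $Q_*(A')\ge\frac12A^{0.49}$, and apply Proposition~\ref{prop:grow} with $H=1$. Let $\ell\ge w$ be the axes of the frame in the original units. Rates per original length are bounded, so the proposition along the short axis gives $w\ge cA^{0.49}$. Hence $\ell\le CA^{0.51}$. In the original units, the proposition now reads $\ut_u(cA^{0.49})\ge cA^{-0.02}$ for all $u$. In particular,
\begin{equation}\label{eq:poly}
\ut_u(h)\ge h^{-1/10}\quad\text{for all $u$ and all large $h$.}
\end{equation}

\subsection{Exponential decay}

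We work in the original units, and all estimates are uniform in the direction. By \eqref{eq:poly} and Lemma~\ref{lem:decay}(i), a black path of diameter $n$ in a free box of size $O(n)$ has probability at most $\exp(-n^{0.8})$. By Lemma~\ref{lem:decay}(ii), black paths have stretched exponential decay under $\phi^0$. The same holds for white paths with wired boundary conditions.

In a window of size $\delta/3$, a black arch over a central interval of length $\delta/10$ thus has $\phi^1$-probability at least $\frac12$. Lemma~\ref{lem:chain} and the dual statement give $\kappa(\delta,H)\le C/\delta$ for every $H$.

Next place such a window in the middle of a strip defining $\beta(\delta)$. Consider the comb with $N=\lceil\delta^{1/3}\rceil$ intervals of length $\delta^{0.6}$. Making the boundary conditions on the window free changes probabilities by a factor at most $e^{C\delta}$. The black arms then lie in distinct clusters, which we reveal one by one. So the comb has probability at most $\exp(C\delta-cN\delta^{0.8})<\frac12$. Hence one of the intervals carries an arch of some color with probability at least $1/(2N)$. As in Lemma~\ref{lem:rsw}, we get
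\[
\beta(\delta)\le C\delta^{-0.6}\log\delta\le\delta^{-1/2}.
\]

Apply \eqref{eq:R2} with $K=90$ and \eqref{eq:R1} with $K=30$, and let $\lambda\to\infty$. This gives $\ut_u(10\delta)\le\ut_u(30\delta)+C\delta^{-1/2}$. Summing over $\delta,3\delta,9\delta,\dots$ and using \eqref{eq:poly}, we find
\[
\inf_h\ut_u(h)\ge(10\delta)^{-1/10}-C\delta^{-1/2}.
\]
For large $\delta$ this is a positive constant, independent of $u$. Lemma~\ref{lem:decay}(i) and its dual give \Disc.

It remains to check that the cases exclude each other. The first three do, because $\mathcal D_n\cup\mathcal D_n^*$ always occurs. The polynomial lower bounds proved in the next section, together with Lemma~\ref{lem:decay}(ii), separate \Cont\ from them.\qed

\section{Proofs of the corollaries}\label{sec:cor}

\begin{proof}[Proof of Corollary~\ref{cor:maps}]
By finite energy, the frames $E_n=3nL_n$ have mesh tending to $0$. By \Cont, they have bounded cost. Let $E'$ be another such frame, of comparable area. Measured in $E_n$, it has axes of order $D\ge1$ and $1/D$. Let $v$ be its long direction.

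Lemma~\ref{lem:glue} in the two frames gives $\tau_v(C/D)\le C/D$ and $\tau_{v^\perp}(C)\le C$. By Lemma~\ref{lem:mix}(i), for a large constant $C'$ the frame $(C'v,C'v^\perp/D)$ has cost $O(1/D)$. Costs are at least $\log2$, so $D$ is bounded. This proves that $L_n^{-1}L_n'$ is bounded, and that $L_n^{-1}L_m$ is bounded when $m/n$ stays between two positive constants.

For $K$ large, the unit disc of $E_{Kn}$ contains $100$ times that of $E_n$. Otherwise, measured in $E_n$, some rectangle of bounded width and length $cK^2$ would have a black crossing with probability at least a constant independent of $K$. But there are $cK^2$ disjoint places where a white crossing blocks it with conditional probability bounded below. Iterating the inclusion, the short axis $3n/\|L_n\|$ of $E_n$ is at least $cn^c$.

If a rotation $\vartheta$ of angle $\alpha\notin\pi\bbZ$ preserves the model, then $(\vartheta L_n)$ is another valid sequence. Since $\|L_n^{-1}\vartheta L_n\|\ge|\sin\alpha|\,\|L_n\|^2$, the sequence $(L_n)$ is bounded. The estimate at scale $n/C$ then gives the one at scale $n$ with the identity map.
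\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:app}]
Assume \Cont. By the previous proof, the frames $E_{K^j}$ define disjoint nested annuli whose original inner and outer radii grow exponentially in $j$. Each contains a white circuit with conditional probability bounded below. Hence $\phi^1[0\leftrightarrow\partial\Lambda_n]\le n^{-c}$, and the absence of an infinite cluster implies $\phi^0=\phi^1$ \cite{Gri}. Consecutive frames are comparable, so $O(\log n)$ black circuits and crossings join $0$ to $\partial\Lambda_n$. FKG gives the lower bound.

Under \Disc, Lemma~\ref{lem:decay}(ii) gives exponential decay of black paths under $\phi^0$ and of white paths under $\phi^1$. The latter implies $\phi^1[0\leftrightarrow\infty]>0$.

Finally let $p_e\equiv p$. By \cite[Theorem 1.2]{DRT}, in its quasi-transitive form, $\phi^1_{\Lambda_n}[0\leftrightarrow\partial\Lambda_n]$ decays exponentially for $p<p_c$. By \cite[Theorem 1.4]{DRT}, the critical points of $\bbG$ and of its dual graph are dual to each other. So \Sub\ holds below $p_c$ and \Sup\ above. By Lemma~\ref{lem:decay}(iii) both conditions are open in $p$, so neither holds at $p_c$.
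\end{proof}

\end{document}
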